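\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref,a4}

\DeclareMathOperator*{\LIM}{LIM}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\img}{img}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand\RS{\mathrm{RS}}
\newcommand\e{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\bD{\mathbf D}
\newcommand\bG{\mathbf G}
\newcommand\dets{{\det}_*}
\newcommand\detp{{\det}_\psi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
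\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Cheeger--M\"uller theorem for Rumin and BGG complexes]{A Cheeger--M\"uller theorem for Rumin and BGG complexes on equiregular sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an analytic torsion for every graded Rockland complex over a closed manifold with an equiregular bracket generating distribution. No purity assumption is needed, so that all Rumin complexes and the BGG complexes of all flat parabolic geometries are covered. For every formally exact complex of finite type we prove that this torsion agrees with the Ray--Singer torsion up to the integral of a local density, and that this density vanishes if the homogeneous dimension is odd. This gives an exact Cheeger--M\"uller theorem for Engel structures, for $(3,5)$ and $(3,6)$ distributions, and for all BGG complexes on conformally or projectively flat manifolds of odd dimension.
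\end{abstract}

\keywords{Analytic torsion; Cheeger--M\"uller theorem; Rumin complex; BGG complex; graded Rockland complex; sub-Riemannian geometry}
\subjclass[2020]{58J52 (primary) and 53C17, 58A30, 58J10}

\maketitle

\section{Introduction}\label{S:intro}

The theorem of Cheeger and M\"uller \cite{Ch79,M78,M93,BZ92} identifies a spectral invariant of the de~Rham complex, the Ray--Singer torsion \cite{RS71}, with the Reidemeister torsion. In the presence of a bracket generating distribution, the de~Rham complex can be replaced by smaller hypoelliptic complexes of higher order operators, notably Rumin complexes \cite{R94,R99,R01} and BGG complexes \cite{CSS01,DH22}. In this paper we define an analytic torsion for all of these complexes and extend the Cheeger--M\"uller theorem to them.

The first such torsion is due to Rumin and Seshadri \cite{RS12} and concerns contact manifolds. Haller \cite{H22} extended their definition to all \emph{pure} complexes, that is, those in which every bundle has a single weight. For Rumin complexes this is a severe restriction. Apart from the full tangent bundle, only contact and $(2,3,5)$ distributions are known to satisfy it \cite[Section~3.7]{H22}, and it fails for Engel structures. Complexes with several weights are usually studied after conjugation with pseudodifferential operators \cite{R01,DH22}, which puts them out of reach of the heat kernel construction in \cite{DH20}.

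In the pure case, comparisons with the Ray--Singer torsion have been obtained on special manifolds. The two torsions agree on CR Seifert 3-manifolds \cite{RS12} and on $(2,3,5)$ nilmanifolds \cite{H23}; see \cite{K20,He26} for spheres and other symmetric contact manifolds. On general contact manifolds, Albin and Quan \cite{AQ22} showed that they differ by a local term.

To state our results, let $\cD$ be an equiregular bracket generating distribution on a closed connected manifold $M$ of dimension $m$. Let $n$ denote the homogeneous dimension, i.e., the Hausdorff dimension of any sub-Riemannian metric on $\cD$. The case $\cD=TM$ is allowed. We consider a graded Rockland complex of differential operators \cite{DH22},
\[
\cdots\to\Gamma^\infty(E^{q-1})\xrightarrow{D}\Gamma^\infty(E^q)\xrightarrow{D}\Gamma^\infty(E^{q+1})\to\cdots.
\]
Each bundle splits according to weights, $E^q=\bigoplus_{0\le p\le c}E^q_p$, and the component of $D$ from weight $p$ to weight $p'$ has Heisenberg order at most $p'-p$. Let $P$ act by $p$ on $E^q_p$, and let $S=1+\nabla_\cD^*\nabla_\cD$ be a sub-Laplacian preserving these summands. We introduce the differential operators
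\begin{equation}\label{E:Delta}
\delta:=S^PD^*S^{c-P},\qquad\Delta:=(\delta D)^2+S^cD\delta.
\end{equation}
We will see that $\ker\Delta$ represents the cohomology and that $\Delta$ has a zeta regularized determinant. The \emph{analytic torsion} is the norm
\begin{equation}\label{E:tor}
\|-\|_{E,D}:=\prod_q\left(\frac{\dets\bigl(\Delta|_{E^q}\bigr)}{\prod_p\dets\bigl(S|_{E^q_p}\bigr)^p}\right)^{(-1)^{q+1}/2}|-|
\end{equation}
on the line $\sdet H^*(E,D)=\bigotimes_q(\det H^q(E,D))^{(-1)^q}$. Here $|-|$ is induced by the inner product $\langle S^{-P}u,u\rangle$ on $\ker\Delta$. If the complex is pure, then $\|-\|_{E,D}$ may also denote the torsion of \cite{RS12,H22}. All results below hold for either definition.

A chain map of graded order zero will be called a \emph{graded quasi-isomorphism} if it induces a fiberwise quasi-isomorphism of the associated graded tensorial complexes, see Section~\ref{SS:complexes}. A density is \emph{locally computable} if its value at $x$ is determined by the germ at $x$ of the data involved, naturally with respect to local isomorphisms.

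\begin{theorem}\label{T:inv}
If $\Phi\colon(E,D)\to(E',D')$ is a graded quasi-isomorphism of graded Rockland complexes, then
\[
\|-\|_{E,D}=\exp\Bigl(\int_M\alpha\Bigr)\cdot\Phi^*\|-\|_{E',D'}
\]
for a locally computable density $\alpha$ which vanishes if $n$ is odd. In particular, for odd $n$ the analytic torsion does not depend on any of the choices made in its construction.
\end{theorem}

Let $F$ be a flat complex vector bundle with a compatible filtration, for instance the trivial one, see Section~\ref{SS:deRham}. A \emph{graded resolution} of $F$ is a complex $(E,D)$ of graded order zero together with a graded quasi-isomorphism to the de~Rham complex $\Omega^*(M;F)$. Such a complex is graded Rockland, and $H^*(E,D)=H^*(M;F)$. Rumin complexes and the BGG complexes of flat parabolic geometries are graded resolutions. More generally, so is every complex which is formally exact and of finite type, see Proposition~\ref{P:formal}. The latter is a condition on the principal symbol alone.

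Let $\|-\|_{\RS,g,h}$ be the Ray--Singer torsion \cite{BZ92} associated with a Riemannian metric $g$ and a Hermitian metric $h$ on $F$. The metric $g$ splits the filtration of $TM$ generated by $\cD$. Let $\nabla^0$ be the block diagonal part of the Levi-Civita connection $\nabla^g$, and put
\begin{equation}\label{E:RSD}
\|-\|_{\RS,\cD}:=\exp\Bigl(\frac12\int_M\theta\wedge\tilde e(\nabla^0,\nabla^g)\Bigr)\cdot\|-\|_{\RS,g,h}.
\end{equation}
Here $\theta=\tr(h^{-1}\nabla^Fh)$, and $\tilde e$ is the Chern--Simons form of the Euler class. Corrections of this type appear in \cite{BH06}. The exponential factor equals one if $m$ is odd or $h$ is unimodular. Our main result is the following.

\begin{theorem}\label{T:main}
For every graded resolution $(E,D)$ of $F$ we have
\[
\|-\|_{E,D}=\exp\Bigl(\int_M\alpha\Bigr)\cdot\|-\|_{\RS,\cD}
\]
with a locally computable density $\alpha$. If $n$ is odd, then $\alpha=0$ and thus
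\[
\|-\|_{E,D}=\|-\|_{\RS,\cD}.
\]
\end{theorem}

\begin{corollary}\label{C:odd}
The analytic torsion equals the Reidemeister torsion for:
\begin{enumerate}[(a)]
\item every Rumin complex in odd homogeneous dimension, twisted by a unimodular flat bundle;
\item every BGG complex of a closed flat parabolic geometry of odd homogeneous dimension, the Reidemeister torsion being that of the tractor bundle.
\end{enumerate}
\end{corollary}

Part (a) applies to all Engel structures ($n=7$), all $(3,6)$ distributions ($n=9$), and all $(3,5)$ distributions ($n=7$). The last class contains the derived distribution $[\cD,\cD]$ of any $(2,3,5)$ distribution $\cD$. Part (b) applies to conformally flat and projectively flat manifolds of odd dimension. There the complexes are pure and elliptic, and the torsion is an alternating product of the ordinary determinants of $D^*D$. Even this case appears to be new. Torsions of conformal BGG complexes in even dimensions were considered by Branson and Gover \cite{BG04}.

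The parity assumption cannot be dropped. For a rescaled Rumin complex on the sphere $S^{2k+1}$, the two torsions differ by the factor $k!$, see \cite{K20}. We do not compute $\alpha$ for even $n$. Nevertheless, two exact statements hold for all $n$.

\begin{corollary}\label{C:all}
Let $(E,D)$ be a graded resolution of $F$.
\begin{enumerate}[(a)]
\item If all data are twisted by a unitary flat bundle of rank $k$, then the quotient $\|-\|_{E,D}/\|-\|_{\RS,g,h}$ is raised to the $k$-th power.
\item Suppose that $E^q$ has the single weight $p_q$, with $p_q<p_{q+1}$, and let $\zeta_q$ be the zeta function of the Rumin--Seshadri operator \eqref{E:RSop} on $E^q$. Then
\[
\sum_q(-1)^qp_q\bigl(\zeta_q(0)+\dim H^q(M;F)\bigr)=\chi(M)\sum_p\bigl(\tfrac n2+p\bigr)\rk F_p.
\]
\end{enumerate}
\end{corollary}

By (a), every Rumin complex computes the quotient of the Reidemeister torsions of two acyclic unitary flat bundles of equal rank. By (b), the invariant in \cite[Section~3.4]{H22} which governs the behavior of the torsion under constant rescaling of the metric is always zero. This was left open there.

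The proofs do not require the small eigenvalues of the Hodge Laplacian in the sub-Riemannian limit, which are analyzed in \cite{AQ22}. We truncate all determinants at a length scale $\e$, and show that the quotient of two truncated torsions is given by a single Fredholm determinant. The operator in question and its inverse are both localized at scale $\e$, because the mapping cone of $\Phi$ can be contracted by a differential operator. Hence the logarithm of this determinant has a local asymptotic expansion as $\e\to0$. The symmetry $\e\mapsto-\e$ removes the constant term if $n$ is odd.

Several ingredients have precedents. The Sobolev inner product $\langle S^{-P}u,u\rangle$ goes back to Rumin \cite{R99,R01}. Regarding a quotient of torsions as the torsion of a mapping cone is the idea of the relative torsion of Carey, Mathai and Mishchenko, see \cite{BFK01}. The algebra in Section~\ref{S:rescale} is modeled on the Schwartz algebra of a tangent groupoid \cite{CR08,EY19} and is described by commutators in the manner of Beals. The parity argument is related to those in \cite{KV95,DH20}. Mickler \cite{Mi26} recently proved an invariance theorem for flat superconnections in odd dimensions, using gauge transformations by bundle maps.

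Section~\ref{S:torsion} contains the definition of the torsion, and Section~\ref{S:rescale} the analysis at scale $\e$. Theorem~\ref{T:inv} is proved in Section~\ref{S:inv} and Theorem~\ref{T:main} in Section~\ref{S:RS}. In Section~\ref{S:examples} we turn to Rumin and BGG complexes and derive the corollaries.

\section{Analytic torsion of graded Rockland complexes}\label{S:torsion}

In this section we recall the graded Heisenberg calculus and establish a Hodge theorem for the operator $\Delta$ in \eqref{E:Delta}.

\subsection{Differential operators on filtered manifolds}

Put $T^{-1}M:=\cD$ and $T^{-w-1}M:=T^{-w}M+[\cD,T^{-w}M]$. By assumption these are subbundles, and $T^{-r}M=TM$ for some $r$. The associated graded $\mathfrak tM=\bigoplus_w\mathfrak t^{-w}M$ is a bundle of nilpotent Lie algebras generated by $\mathfrak t^{-1}M$, and $n=\sum_ww\rk\mathfrak t^{-w}M$. Let $\mathcal T_xM$ be the simply connected group with Lie algebra $\mathfrak t_xM$. Differentiation along a section of $T^{-w}M$ has Heisenberg order at most $w$.

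Let $E=E_{\ge0}\supseteq E_{\ge1}\supseteq\cdots$ be a complex vector bundle with a finite filtration. A Hermitian metric splits it as $E=\bigoplus_pE_p$, and $P$ denotes multiplication by the \emph{weight} $p$ on $E_p$. A differential operator $A\colon\Gamma^\infty(E)\to\Gamma^\infty(E')$ has \emph{graded order} $k$ if its component from $E_p$ to $E'_{p'}$ has Heisenberg order at most $k+p'-p$. The matrix of the corresponding Heisenberg principal symbols is the \emph{graded symbol} $\sigma_x(A)$, a left invariant operator on $\mathcal T_xM$. It is compatible with products and adjoints. One calls $A$ \emph{graded Rockland} if $\sigma_x(A)$ is injective on the smooth vectors of every non-trivial irreducible unitary representation of $\mathcal T_xM$, for all $x$. An operator of graded order zero does not lower weights, and its weight preserving part is a bundle map $\gr(A)$. These notions do not depend on the splittings \cite{DH22}.

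Choose a volume density, a Euclidean metric on $\cD$, and a connection on each $E_p$. Let $\nabla_\cD$ denote covariant differentiation along $\cD$ and put $S:=1+\nabla_\cD^*\nabla_\cD$. Since $\mathfrak t^{-1}_xM$ generates $\mathfrak t_xM$, the symbol of $S$ is positive definite on the smooth vectors of every non-trivial irreducible unitary representation. By \cite[Theorem~2]{DH20}, $S^{s/2}$ is an invertible pseudodifferential operator of Heisenberg order $s$. Hence the norms
\[
\|u\|_{(s)}:=\|S^{(s-P)/2}u\|,\qquad s\in\R,
\]
define the graded Sobolev spaces $H^{(s)}$ of \cite{DH22}. We need two facts from that paper. An operator $A$ of graded order $k$ maps $H^{(s+k)}$ continuously to $H^{(s)}$. If $A$ is graded Rockland and $u$ is a distribution with $Au\in H^{(s)}$, then $u\in H^{(s+k)}$ and
\begin{equation}\label{E:reg}
\|u\|_{(s+k)}\le C\bigl(\|Au\|_{(s)}+\|u\|_{(s)}\bigr).
\end{equation}

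We call a differential operator $L$ on $E$ \emph{admissible} if it is graded Rockland of even graded order $k>0$, and symmetric and non-negative on $H^{(0)}$. An example is $S$. By the regularity just stated, $L$ is essentially self-adjoint with compact resolvent, and we have an equivalence of norms
\begin{equation}\label{E:scale}
\|u\|_{(s)}\asymp\|(1+L)^{s/k}u\|_{(0)},\qquad s\in\R.
\end{equation}
Indeed, this follows from \eqref{E:reg} for $s=0,k,2k,\dotsc$, and then by interpolation and duality for all $s$. We will see in Lemma~\ref{L:zeta} that $\zeta_L(s)=\sum_{\lambda>0}\lambda^{-s}$, summed over the positive eigenvalues, has a meromorphic continuation which is regular at zero. We put $\dets L:=\exp(-\zeta_L'(0))$.

Let $\cL$ denote the continuous operators on smooth sections which have a formal adjoint of the same kind. The smoothing operators form an ideal in $\cL$. For operators that differ from the identity by a smoothing operator, $\det$ denotes the Fredholm determinant. It is multiplicative, invariant under conjugation by invertible elements of $\cL$, and equal to one on unipotent operators.

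\subsection{Graded Rockland complexes}\label{SS:complexes}

A \emph{graded complex} $(E,D)$ is a finite complex of differential operators of graded order zero. It is \emph{graded Rockland} if its symbol sequence is exact on the smooth vectors of every non-trivial irreducible unitary representation of every $\mathcal T_xM$. A chain map $\Phi\colon(E,D)\to(E',D')$ of graded order zero is a \emph{graded quasi-isomorphism} if
\[
\gr(\Phi)\colon(E_x,\gr(D))\to(E'_x,\gr(D'))
\]
induces an isomorphism in cohomology for every $x$. The mapping cone of $\Phi$ consists of the bundles $E'^q\oplus E^{q+1}$ with the differential
\[
\bD_\Phi=\begin{pmatrix}D'&\Phi\\0&-D\end{pmatrix}.
\]
A \emph{contraction} is an operator $\gamma$ of degree $-1$ with $[\bD_\Phi,\gamma]=1$, where the bracket is the graded commutator.

\begin{lemma}\label{L:cone}
The cone of a graded quasi-isomorphism has a contraction which is a differential operator of graded order zero with locally computable coefficients. Hence $\Phi$ induces an isomorphism in cohomology, and if one of the two complexes is graded Rockland, then so is the other.
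\end{lemma}

\begin{proof}
The tensorial complex $\partial=\gr(\bD_\Phi)$ is acyclic and is contracted by the bundle map $\gamma_0=\partial^*(\partial\partial^*+\partial^*\partial)^{-1}$. Thus $[\bD_\Phi,\gamma_0]=1-T$, where $T$ commutes with $\bD_\Phi$ and strictly raises weights. The finite sum $\gamma=\gamma_0\sum_jT^j$ is a contraction. Its symbol contracts the cone of $\sigma_x(\Phi)$ in every representation.
\end{proof}

\subsection{Hodge theory}

Let $(E,D)$ be a graded Rockland complex, and fix an integer $c\ge1$ which bounds all weights. Put $W:=S^P$, $V:=S^{c-P}$, and
\[
B:=D^*VD\,W\,D^*VD+VD\,W\,D^*V.
\]
Then $B=B^*$, and the operator in \eqref{E:Delta} is $\Delta=WB$.

\begin{lemma}\label{L:adm}
The operator $\Delta$ is admissible of graded order $4c$, and its kernel is $\ker D\cap\ker(D^*V)$.
\end{lemma}

\begin{proof}
Let $\check E$ be the bundle $E$ with all weights negated. Then $D^*$ has graded order zero on $\check E$, the operator $W\colon\check E\to E$ has graded order zero, and $V\colon E\to\check E$ has graded order $2c$. Hence $\Delta$ has graded order $4c$. Moreover,
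\[
\langle W^{-1}\Delta u,u\rangle=\langle WD^*VDu,D^*VDu\rangle+\langle WD^*Vu,D^*Vu\rangle.
\]
Since $V$ and $W$ are positive definite, $\Delta$ is symmetric and non-negative on $H^{(0)}$ and has the stated kernel.

The same computation applies to the symbols in a non-trivial irreducible unitary representation. Thus $\sigma_x(\Delta)u=0$ implies $\sigma_x(D)u=0$ and $\sigma_x(D^*V)u=0$. By exactness, $u=\sigma_x(D)u'$. Therefore $\langle\sigma_x(V)u,u\rangle=\langle\sigma_x(D^*V)u,u'\rangle=0$, whence $u=0$.
\end{proof}

The operator $B$ is designed to make $D$ a partial isometry. This rests on the following identity.

\begin{lemma}\label{L:ring}
Let $d,d',w$ be elements of a unital ring such that $d^2=0=d'^2$ and $b:=d'dwd'd+dwd'$ is invertible. Then
\[
d(b^{-1}d'b)+(b^{-1}d'b)d=1.
\]
\end{lemma}

\begin{proof}
The two summands of $b$ annihilate each other, so both commute with $b$. Put $e:=dwd'b^{-1}$, and note that $de=0$. From $d'b=d'dwd'$ we get $b^{-1}d'bd=1-e$ and $d'b=d'be$. Hence
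\[
db^{-1}d'b=d(b^{-1}d'bd)wd'b^{-1}=d(1-e)wd'b^{-1}=e.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:Hodge}
Let $\Pi$ and $\Pi_0$ be the projections onto $\ker\Delta$ which are orthogonal for $\langle V-,-\rangle$ and $\langle W^{-1}-,-\rangle$, respectively. Put $\hat G:=B+\Pi^*W^{-1}\Pi$ and $U:=1+\Pi-\Pi_0$. Then $U$ is unipotent, and
\begin{equation}\label{E:Ghat}
\hat G=U^*W^{-1}(\Delta+\Pi_0)U
\end{equation}
is positive definite and invertible in $\cL$. Moreover, $D^\dagger:=\hat G^{-1}D^*\hat G$ satisfies $[D,D^\dagger]=1-\Pi$. In particular, $\ker\Delta=H^*(E,D)$.
\end{lemma}

\begin{proof}
The two projections have the same range, so $(\Pi-\Pi_0)^2=0$, $BU=B$, and $\Pi_0U=\Pi$. Since $W^{-1}(\Delta+\Pi_0)=B+\Pi_0^*W^{-1}\Pi_0$, we obtain \eqref{E:Ghat}, and with it positivity and invertibility.

The operators $d=D$ and $d'=V^{-1}D^*V$ are annihilated by $\Pi$ from both sides. Apply Lemma~\ref{L:ring} in the ring $(1-\Pi)\cL(1-\Pi)$, with $w=(1-\Pi)WV(1-\Pi)$. Here $b=V^{-1}B$. The invertible operator
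\[
V^{-1}\hat G=b+\Pi V^{-1}W^{-1}\Pi
\]
is block diagonal. Hence $b$ is invertible in this ring, and $D^\dagger=b^{-1}d'b$.
\end{proof}

\subsection{Analytic torsion}

In view of Lemmas~\ref{L:adm} and~\ref{L:Hodge}, formula \eqref{E:tor} defines a norm on $\sdet H^*(E,D)$.

\begin{remark}
For a finite dimensional complex, with any positive definite $V$ and $W$, this construction gives the usual torsion. Indeed, by Lemma~\ref{L:Hodge} the inner product $\langle\hat G-,-\rangle$ induces the norm $|-|$ on $\sdet H^*$. Passing to the original inner product multiplies this norm by $\sdet(\hat G)^{-1/2}$. By \eqref{E:Ghat}, this is the factor in \eqref{E:tor}.
\end{remark}

The complex is \emph{pure} if $E^q$ has a single weight $p_q$ and $p_q<p_{q+1}$. These are the Rockland complexes considered in \cite[Section~2]{H22}. In this case, put $N_q:=p_q$ and choose positive integers $a_q$ and $\kappa$ such that $a_q(N_{q+1}-N_q)=\kappa$. The Rumin--Seshadri operator on $E^q$,
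\begin{equation}\label{E:RSop}
\Box_q:=(DD^*)^{a_{q-1}}+(D^*D)^{a_q},
\end{equation}
is formally self-adjoint and Rockland of order $2\kappa$. It is thus admissible when $E^q$ is given weight zero. The torsion of \cite{RS12,H22} is
\begin{equation}\label{E:torpure}
\prod_q(\dets\Box_q)^{(-1)^qN_q/2\kappa}\,|-|_{L^2},
\end{equation}
where $|-|_{L^2}$ is induced by the $L^2$ inner product on $\ker\Box$. For the de~Rham complex, with $N_q=q$ and $a_q=\kappa=1$, this formula gives the Ray--Singer torsion.

\section{Rescaled operators}\label{S:rescale}

In this section we study families of operators in $\cL$ which depend smoothly, together with their adjoints, on a parameter $\e\in(0,1]$. All estimates are uniform in $\e$. Operators between different bundles are regarded as operators on the direct sum.

\subsection{Bounded families}

An \emph{$\e$-differential operator} is a finite sum $A_\e=\sum_{j\ge0}\e^jA_j$ in which $A_j$ has Heisenberg order at most $j$. These operators form a $*$-algebra. It is generated by $\e$, the bundle maps, and the operators $\e^w\nabla_X$ with $X\in\Gamma^\infty(T^{-w}M)$. We call $A_\e$ \emph{even} if $A_{-\e}=(-1)^PA_\e(-1)^P$. If $A$ has even graded order $k$, then
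\[
A_\e:=\e^k\e^PA\e^{-P}
\]
is an even $\e$-differential operator. For instance, $S_\e=\e^2S$.

Put $\|u\|_s:=\|(1+S_\e)^{s/2}u\|$. A family $A$ is \emph{bounded} if for every $s$ there exist $t$ and $C$ such that
\[
\|Au\|_s+\|A^*u\|_s\le C\|u\|_t.
\]
It is \emph{uniformly smoothing} if $\|Au\|_s\le C_s\|u\|_{-s}$ for all $s$. The bounded families form a $*$-algebra, in which the uniformly smoothing ones form an ideal.

For $s\ge0$ we have $\|u\|_s\asymp\|u\|+\e^s\|S^{s/2}u\|$. Hence $\e$-differential operators are bounded. Conversely, $(1+S_\e)^j$ is $\e$-differential, so the two notions do not depend on $S$. For the same reason, multiplication by a family of functions is bounded if the functions and all their iterated derivatives along the vector fields $\e^wX$ are uniformly bounded.

\subsection{Operators localized at scale $\e$}

Fix $x\in M$. Choose a frame $X_1,\dotsc,X_m$ near $x$ which is adapted to the filtration, with $X_i$ of weight $w_i$. Let $y$ denote the coordinates given by $\exp(\sum y_iX_i)(x)$. A smooth function has \emph{order $\ge j$} if its Taylor series at $x$ contains only monomials $y^\beta$ with $\sum w_i\beta_i\ge j$. Exponential coordinates are privileged, see \cite{J14}. This means that
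\begin{equation}\label{E:priv}
X_i=\sum_ja_{ij}\partial_{y_j},\qquad\partial_{y_i}=\sum_jb_{ij}X_j,
\end{equation}
where $a_{ij}$ and $b_{ij}$ have order $\ge w_j-w_i$. Trivialize each $E_p$ near $x$ in such a way that the $L^2$ norm becomes the standard one with respect to $dy$.

Put $R:=r!$. Let $\nu$ be a smooth function on $M$ which is positive off $x$ and equals $\sum y_i^{2R/w_i}$ near $x$. Let $\mathcal E$ be a skew-adjoint first order operator with scalar coefficients, supported in the chart, which equals $\sum w_iy_i\partial_{y_i}+\frac n2$ near $x$. Define
\[
\rho:=(1+\e^{-2R}\nu)^{1/2R},\qquad\Theta:=\partial_\e+\e^{-1}\mathcal E.
\]
Write $\e\cdot v:=(\e^{w_1}v_1,\dotsc,\e^{w_m}v_m)$ and $(U_\e u)(v):=\e^{n/2}u(\e\cdot v)$. Near $x$, the unitary rescaling $U_\e$ transforms $\Theta$ into $\partial_\e$, and $\rho$ into a fixed weight function on $\R^m$. Away from $x$ we have $\rho\asymp\e^{-1}$. Using finitely many frames, we make all these choices uniformly in $x$. From now on estimates are uniform in $x$ too.

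Let $\cA$ consist of the families $A$, possibly depending on $x$, for which $\ad_\rho^j(A)$ is bounded for every $j\ge0$. Let $\cI\subseteq\cA$ consist of those for which all $\ad_\rho^j(A)$ are uniformly smoothing. For families that do not depend on $x$, define
\begin{align*}
\cB&:=\{A:\ad_\Theta^j(A)\in\rho^{rj}\cA\text{ for all }j\ge0\},\\
\cK&:=\{A:\ad_\Theta^j(A)\in\rho^{rj}\cI\text{ for all }j\ge0\}.
\end{align*}
We write $\equiv$ for congruence modulo $\cK$.

\begin{lemma}\label{L:B}
\begin{enumerate}[(a)]
\item $\cB$ is a $*$-algebra containing the $\e$-differential operators, and $\cK$ is a $*$-ideal in $\cB$.
\item If $A\in\cB$ has a bounded inverse, then $A^{-1}\in\cB$.
\item Let $A(t)\in\cB$ depend continuously on a further parameter $t$. Suppose that each defining estimate holds with Sobolev indices independent of $t$ and a constant integrable in $t$. Then $\int A(t)\,dt\in\cB$. The same holds for $\cK$.
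\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cO_l$ be the space of finite sums of terms $\e^{-j}b$, where $j\le l$ is an integer and $b$ is a smooth function, or bundle map, of order $\ge j$. For $l\ge0$ its elements are $O(\rho^l)$. By \eqref{E:priv}, differentiation along $\e^wX$ maps $\cO_l$ to $\cO_{l-1}$. Applying this to $\e^{-2R}\nu\in\cO_{2R}$ and using the chain rule, we see that all derivatives of $\rho$ of positive order along these vector fields are uniformly bounded. Therefore $\cA$ contains $\rho^{-1}$, the spaces $\rho^{-l}\cO_l$ for $l\ge0$, and the $\e$-differential operators.

By the Leibniz rule, $\cA$ is a $*$-algebra with $*$-ideal $\cI$. Both are stable under conjugation by $\rho^{\pm1}$, since $\rho A\rho^{-1}=A+\ad_\rho(A)\rho^{-1}$ and $\rho^{-1}A\rho=A-\rho^{-1}\ad_\rho(A)$. As $\ad_\Theta$ is a derivation commuting with adjoints, $\cB$ is a $*$-algebra with $*$-ideal $\cK$.

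If $b$ has order $\ge j$, then $[\mathcal E,b]-jb$ has order $\ge j+1$. Hence $\ad_\Theta$ maps $\cO_l$ to $\cO_{l+1}$. In the same way, \eqref{E:priv} shows that $w_iX_i+[\mathcal E,X_i]=\sum_kc_{ik}X_k$ near $x$, with $c_{ik}$ of order $\ge w_k-w_i+1$. Thus
\[
\ad_\Theta(\e^{w_i}X_i)=\sum_k\e^{w_i-w_k-1}c_{ik}\cdot\e^{w_k}X_k
\]
has coefficients in $\cO_r$. Away from $x$, the order conditions are vacuous. By induction, $\ad_\Theta^j(\e^w\nabla_X)$ is a combination of $\e$-differential operators with coefficients in $\cO_{rj}$. This proves (a).

For a derivation $\partial$, the operator $\partial^j(A^{-1})$ is a sum of terms
\begin{equation}\label{E:inverse}
\pm A^{-1}\partial^{j_1}(A)A^{-1}\cdots\partial^{j_l}(A)A^{-1},\qquad j_i\ge1,\quad\textstyle\sum j_i=j.
\end{equation}
Taking $\partial=\ad_\rho$ gives $A^{-1}\in\cA$. Taking $\partial=\ad_\Theta$ then gives (b). Part (c) follows by integrating the estimates.
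\end{proof}

We call a family \emph{local} if it is obtained from even $\e$-differential operators by a finite sequence of linear combinations, products, adjoints, inversions as in (b), and integrations as in (c). In all our applications, the sequence of operations does not depend on the global geometry.

\begin{proposition}\label{P:trace}
If $K\in\cK$ is local, then, as $\e\to0$,
\[
\tr K_\e\sim\sum_{j\ge0}\e^{j-n}\int_M\alpha_j
\]
with smooth densities $\alpha_j$ which vanish for odd $j$. The value $\alpha_j(x)$ depends only on the germs at $x$ of the differential operators from which $K$ is built.
\end{proposition}

\begin{proof}
Let $k(\e,v,v')$ be the kernel of $U_\e K_\e U_\e^{-1}$, for small $\e$ and bounded $v,v'$. Then $\partial_\e^jk$ is the rescaled kernel of $\ad_\Theta^j(K)$. On bounded sets $\rho$ is bounded, and by \eqref{E:priv} the derivatives $\partial_v^\beta$ are combinations of $\e$-differential operators with bounded coefficients. By the Sobolev embedding theorem, all derivatives of $k$ are locally bounded, uniformly in $\e$ and $x$. Hence $k$ has a Taylor expansion $\sum\e^jk_j(v,v')$ at $\e=0$. Since $\tr K_\e(x,x)=\e^{-n}\tr k(\e,0,0)\,|dy|$, we obtain the asymptotic expansion, with $\alpha_j(x)=\tr k_j(0,0)\,|dy|$.

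We next show that $\alpha_j$ is smooth. The density $\mu_\e(x)=\e^n\tr K_\e(x,x)$ has $C^l$-norm $O(\e^{-n_l})$ for some $n_l$. For any $J$, a fixed finite linear combination $\tilde\mu_\e$ of the densities $\e^{-j}\mu_{\e/i}$, $i=1,2,\dotsc$, equals $\alpha_j+O(\e^J)$ uniformly. If $J$ is large, interpolation between $C^0$ and $C^{2l}$ gives $\|\tilde\mu_\e-\tilde\mu_{\e/2}\|_{C^l}=O(\e)$. Thus $\alpha_j$ is of class $C^l$.

It remains to prove locality and parity. Fix $x$. Let $\mathcal W$ be the space of smooth families of sections $u_\e$ for which all $\|\rho^l\Theta^ju_\e\|_s$ are bounded. It is preserved by $\cB$. Let $\chi$ be a cutoff function near $x$. For $u\in\mathcal W$, the functions $U_\e(\chi u_\e)$ and all their $\e$-derivatives are bounded in the Schwartz space $\mathcal S$ of vector valued functions on $\R^m$, again by \eqref{E:priv}. They therefore have a Taylor series $\hat u\in\mathcal S[[\e]]$. By Borel's lemma every series occurs. Furthermore, $\hat u=0$ if and only if $\|u_\e\|_s=O(\e^\infty)$ for all $s$. Consequently, every $A\in\cB$ induces an operator $\hat A$ on $\mathcal S[[\e]]$, given by $\hat A\hat u=\widehat{Au}$.

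The map $A\mapsto\hat A$ is a unital homomorphism, so it respects inverses. It commutes with the integrals in Lemma~\ref{L:B}(c). It also respects adjoints, because $\langle u_\e,u'_\e\rangle$ has the Taylor series $\langle\hat u,\hat u'\rangle$.

If $A$ is $\e$-differential, then the coefficients of $U_\e A_\e U_\e^{-1}$ extend smoothly across $\e=0$, and $\hat A$ is their Taylor series. This depends only on the germ of $A$ at $x$. If $A$ is even, then $\hat A$ commutes with the involution
\[
\hat u(\e,v)\mapsto(-1)^P\hat u\bigl(-\e,(-1)\cdot v\bigr).
\]
Both properties pass to every local family. Finally, $\hat Ku=\sum_j\e^j\int k_j(-,v')u(v')\,dv'$ for $u\in C_c^\infty(\R^m)$. Hence $\hat K$ determines the $k_j$, and
\[
k_j(0,0)=(-1)^j(-1)^Pk_j(0,0)(-1)^P.
\]
Taking traces, we find $\alpha_j=0$ for odd $j$.
\end{proof}

\begin{lemma}\label{L:logdet}
If $Z\in1+\cK$ is local and invertible in $\cB$, then $\log|\det Z|=\tr K$ for a local family $K\in\cK$.
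\end{lemma}

\begin{proof}
Write $Z^*Z=1+T$ with $T\in\cK$. Since $Z^{-1}\in1+\cK$ is uniformly bounded on $L^2$, the operators $1+tT$, $0\le t\le1$, have a uniform positive lower bound. The formula
\[
(1+tT)^{-1}=1-tT+t^2T(1+tT)^{-1}T
\]
shows that their inverses are bounded families, uniformly in $t$. By Lemma~\ref{L:B} we may take $K=\frac12\int_0^1T(1+tT)^{-1}dt$.
\end{proof}

\subsection{Functional calculus}

Let $L_\e$ be an even $\e$-differential operator which, for each $\e$, is non-negative and essentially self-adjoint with discrete spectrum on some Sobolev space. We call it \emph{tame} if the following hold for $\varphi\in C^\infty[0,\infty)$.
\begin{enumerate}[(T1)]
\item If $\varphi$ is bounded, then $\varphi(L_\e)$ is bounded. The Sobolev indices in the estimates do not depend on $\varphi$, and the constants are multiples of $\sup|\varphi|+\|\varphi\|_{C^l[0,1]}$ for some fixed $l$.
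\item If $\varphi$ is a Schwartz function, then $\varphi(L_\e)$ is uniformly smoothing.
\end{enumerate}
We call $L_\e$ \emph{coercive} if the Sobolev space is $L^2$ and for every $s$ there is a $j$ with $\|u\|_s\le C\|(1+L_\e)^ju\|$. In this case every uniformly $L^2$ bounded family commuting with $L_\e$ is bounded, and $L_\e$ is tame by the spectral theorem.

\begin{lemma}\label{L:tame}
If $L$ is admissible, then $L_\e$ is tame.
\end{lemma}

\begin{proof}
Let $k$ be the graded order of $L$, and let the weights lie in $[0,c]$. Put $|u|_s:=\|S_\e^{(s-P)/2}u\|=\e^s\|\e^{-P}u\|_{(s)}$. The spectral theorem for $S$ gives
\begin{equation}\label{E:hom}
|u|_s\le\|u\|_s\quad(s\ge c),\qquad\|u\|_t\le C(|u|_0+|u|_{t+c})\quad(t\ge0).
\end{equation}
By \eqref{E:scale} we have $|u|_s\asymp|(\e^k+L_\e)^{s/k}u|_0$, and $L_\e$ is self-adjoint for $|-|_0$. Hence $|L_\e u|_s\le C|u|_{s+k}$, and
\begin{equation}\label{E:fc}
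|\varphi(L_\e)u|_s\le C\sup_{\lambda\ge0}\bigl((1+\lambda)^{s-s'}|\varphi(\lambda)|\bigr)\,|u|_{s'},\qquad s\ge s'.
\end{equation}

For bounded $\varphi$, write $\varphi(\lambda)=\sum_{j<c}\varphi_j\lambda^j+\lambda^c\tilde\varphi(\lambda)$ with bounded $\tilde\varphi$. The polynomial part yields an $\e$-differential operator. For the remainder, \eqref{E:hom} and \eqref{E:fc} give
\[
\|L_\e^c\tilde\varphi(L_\e)u\|_t\le C\sup|\tilde\varphi|\bigl(|u|_{ck}+|u|_{t+c+ck}\bigr)\le2C\sup|\tilde\varphi|\,\|u\|_{t+c+ck}.
\]
By duality, the estimates used here also hold for $L_\e^*$ with $P$ replaced by $c-P$. Hence the adjoint satisfies the same bound, and (T1) follows.

Now let $\varphi$ be a Schwartz function. Split $u=u'+u''$ according to the spectral subspaces $S_\e\le1$ and $S_\e>1$. All norms $\|u'\|_s$ are comparable, so (T1) gives $\|\varphi(L_\e)u'\|_t\le C\|u\|_{-t}$. Moreover, $|u''|_{-t}\le C\|u\|_{-t}$ for $t\ge0$. Thus \eqref{E:hom} and \eqref{E:fc} give the same bound for $\varphi(L_\e)u''$.
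\end{proof}

We will truncate determinants by means of the function
\[
\psi(\lambda):=\frac\lambda{1-e^{-\lambda}}=\lambda+\frac\lambda{e^\lambda-1}.
\]
Note that $\psi(\lambda)\ge\psi(0)=1$ for $\lambda\ge0$.

\begin{lemma}\label{L:calculus}
Let $L_\e$ be tame. For every Schwartz function $\varphi$, the family $\varphi(L_\e)$ is local and lies in $\cK$. For every real $z$, the family $\psi(L_\e)^z$ is local and lies in $\cB$. Moreover, $\psi(L_\e)\equiv L_\e$.
\end{lemma}

\begin{proof}
By (T1) and \eqref{E:inverse}, the resolvent $(L_\e-z)^{-1}$ lies in $\cB$ for $0<|\Im z|\le1$, and each defining estimate holds with a power of $|\Im z|^{-1}$ as constant. Extend $\varphi$ to a Schwartz function on $\R$. Let $\tilde\varphi$ be an almost analytic extension supported in $|\Im z|\le1$, with $|\bar\partial\tilde\varphi(z)|\le C_l|\Im z|^l(1+|z|)^{-l}$ for all $l$. The Helffer--Sj\"ostrand formula \cite[Chapter~8]{DS99},
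\[
\varphi(L_\e)=\frac1\pi\int_\C\bar\partial\tilde\varphi(z)(L_\e-z)^{-1}\,d\Re z\,d\Im z,
\]
shows that $\varphi(L_\e)$ lies in $\cB$ and is local.

Every Schwartz function is a product of two Schwartz functions. We may thus write $\varphi(L_\e)=\varphi_0(L_\e)\cdots\varphi_j(L_\e)$ for any $j$. If a derivation is applied $j$ times to this product, then each resulting term contains an undifferentiated factor. Using $\ad_\rho$ and (T2), we get $\varphi(L_\e)\in\cI$ for all Schwartz functions $\varphi$. Using $\ad_\Theta$, we then get $\varphi(L_\e)\in\cK$. In particular, $Y:=\psi(L_\e)$ lies in $\cB$ and $Y\equiv L_\e$.

By (T1) and \eqref{E:inverse}, we have $(t+Y)^{-1}\in\cB$ for $t\ge0$, with all constants $O((1+t)^{-1})$. Hence $\cB$ contains $Y^{-1}$, as well as
\[
Y^{-z}=\frac{\sin\pi z}\pi\int_0^\infty t^{-z}(t+Y)^{-1}dt,\qquad0<z<1.\qedhere
\]
\end{proof}

For an operator $L$ as above, with spectral projection $\Pi_0$ onto its kernel, we put
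\[
\detp L:=\det\bigl(\psi(L)^{-1}(L+\Pi_0)\bigr)=\prod_{\lambda>0}(1-e^{-\lambda}).
\]
If a function of $\e$ is the sum of a Laurent polynomial, a multiple of $\log\e$, and a term $o(1)$, then $\LIM$ denotes the constant term of the Laurent polynomial.

\begin{lemma}\label{L:zeta}
Let $L$ be admissible of graded order $k$. Then $\zeta_L$ extends meromorphically to $\C$ and is regular at zero. Moreover, $\LIM\log\detp L_\e=\log\dets L$, and the coefficient of $\log\e$ is $k\zeta_L(0)$.
\end{lemma}

\begin{proof}
The operator $L_\e$ is conjugate to $tL$ with $t=\e^k$. By Lemmas~\ref{L:tame} and~\ref{L:calculus} and Proposition~\ref{P:trace}, $\tr\varphi(tL)$ has an asymptotic expansion in the powers $t^{(j-n)/k}$ for every Schwartz function $\varphi$. For $\varphi(\lambda)=e^{-\lambda}$ this gives the first assertion. For $\varphi(\lambda)=\lambda/(e^\lambda-1)$ we have
\[
t\partial_t\log\detp(tL)=\tr\varphi(tL)-\dim\ker L.
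\]
Hence $\log\detp(tL)$ has an expansion of the required form. Its coefficients can be read off the poles of the Mellin transform
\[
-\int_0^\infty t^{s-1}\log\detp(tL)\,dt=\Gamma(s)\zeta_{\mathrm{Riem}}(s+1)\zeta_L(s).
\]
Since $\Gamma(s)\zeta_{\mathrm{Riem}}(s+1)=s^{-2}+O(1)$, the pole at zero contributes $\zeta_L(0)\log t-\zeta_L'(0)$.
\end{proof}

\section{Homotopy invariance}\label{S:inv}

In this section we compare truncated torsions and prove Theorem~\ref{T:inv}.

\subsection{Regulators}

Consider a finite complex $(E,D)$ whose differential is a local family in $\cB$. A \emph{regulator} is a pair $(G,\hat G)$ of degree preserving families with the following properties.
\begin{enumerate}[(R1)]
\item $G$ is local and invertible in $\cB$, $G\equiv G^*$, and $[D,G^{-1}D^*G]\equiv1$.
\item For each $\e$, the operator $\hat G=\hat G^*$ is positive definite and invertible in $\cL$, and $\hat G-G$ is smoothing. Writing $A^\dagger:=\hat G^{-1}A^*\hat G$, we have $[D,D^\dagger]=1-\Pi$ for a smoothing projection $\Pi$.
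\end{enumerate}
No uniformity in $\e$ is required in (R2). By positivity, $\img\Pi=\ker D\cap\ker D^\dagger$, and this space represents the cohomology. The inner product $\langle\hat G-,-\rangle$ on $\img\Pi$ induces a norm $|-|_{\hat G}$ on $\sdet H^*(E,D)$. We define the \emph{truncated torsion} by
\[
\|-\|_G:=|\sdet(G^{-1}\hat G)|^{-1/2}\,|-|_{\hat G}.
\]

\begin{proposition}\label{P:key}
Let $(E,D)$ and $(E',D')$ have regulators $(G,\hat G)$ and $(G',\hat G')$. Let $\Phi\in\cB$ be a local chain map between them whose cone has a local contraction $\gamma\in\cB$. Then there is a local family $K\in\cK$ such that
\[
\log\frac{\|-\|_G}{\Phi^*\|-\|_{G'}}=\tr K.
\]
\end{proposition}

\begin{proof}
Homotopic chain maps have conjugate cones. Explicitly,
\begin{equation}\label{E:conj}
T_\xi^{-1}\bD_\Phi T_\xi=\bD_{\Phi+D'\xi+\xi D},\qquad T_\xi:=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}.
\end{equation}
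Taking $\xi=-\Phi G^{-1}D^*G$ replaces $\Phi$ by $\Phi(1-[D,G^{-1}D^*G])$. We may therefore assume $\Phi\in\cK$.

On the cone, put $\bD:=\bD_\Phi$, $\bG:=G'\oplus G$, $\hat\bG:=\hat G'\oplus\hat G$, and $\sigma:=\bG^{-1}\bD^*\bG$. By (R1) and $\Phi\in\cK$ we have $[\bD,\sigma]\equiv1$. Hence
\[
\gamma':=\sigma+\gamma(1-[\bD,\sigma])
\]
is a contraction with $\gamma'\equiv\sigma$. The odd operator $X:=\bD+\gamma'$ is invertible in $\cB$, because $X^2=1+\gamma'^2$ is unipotent. Let $Z$ be the restriction of $\bG^{-1}X^*\bG X$ to the even part of the cone. Then $Z$ is local and invertible in $\cB$, and
\[
Z\equiv(\sigma+\bD)^2=[\bD,\sigma]\equiv1.
\]
By Lemma~\ref{L:logdet} it suffices to prove that, for each fixed $\e$,
\begin{equation}\label{E:detZ}
|\det Z|=\left(\frac{\|-\|_G}{\Phi^*\|-\|_{G'}}\right)^2.
\end{equation}

In what follows, determinants and traces of even operators are taken on the even part of the cone. Since $Z=(\bG^{-1}\hat\bG)X^\dagger(\hat\bG^{-1}\bG)X$ and $X$ is odd, we have
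\begin{equation}\label{E:detZ1}
\det Z=\frac{\sdet(G'^{-1}\hat G')}{\sdet(G^{-1}\hat G)}\,\det(X^\dagger X).
\end{equation}

To compute the last factor, put $\Phi_0:=\Pi'\Phi\Pi$ and $\bD_0:=\bD_{\Phi_0}$. The map $\Phi_0$ restricts to an isomorphism $\img\Pi\to\img\Pi'$, and
\[
\gamma_0:=\begin{pmatrix}D'^\dagger&0\\\Phi_0^{-1}\Pi'&-D^\dagger\end{pmatrix}
\]
contracts $\bD_0$. By (R2), the operator $X_0:=\bD_0+\gamma_0$ is a $\hat\bG$-isometry on $\ker\Pi'\oplus\ker\Pi$. On $\img\Pi'\oplus\img\Pi$ it is given by $\Phi_0^{-1}$ and $\Phi_0$. Therefore
\begin{equation}\label{E:detZ2}
\det(X_0^\dagger X_0)=\left(\frac{|-|_{\hat G}}{\Phi^*|-|_{\hat G'}}\right)^2.
\end{equation}

We claim that $\det(X_0^{-1}X)=1$. The smoothing operator $\xi:=D'^\dagger\Phi+\Pi'\Phi D^\dagger$ satisfies $\Phi=\Phi_0+D'\xi+\xi D$. By \eqref{E:conj},
\[
T_\xi XT_\xi^{-1}=X_0+\tau,\qquad\tau:=T_\xi\gamma'T_\xi^{-1}-\gamma_0.
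\]
Here $\tau$ is the difference of two contractions of $\bD_0$, so it has degree $-1$ and anticommutes with $\bD_0$. It is smoothing, since $\gamma'-\sigma$ and $\sigma-\gamma_0$ are. For $0\le t\le1$, the operator $X_t:=X_0+t\tau$ has the inverse $X_t(1+(\gamma_0+t\tau)^2)^{-1}$. This inverse is the sum of $\bD_0$ and terms of negative degree. Hence
\[
\partial_t\log\det(X_0^{-1}X_t)=\tr(X_t^{-1}\tau)=\tr(\bD_0\tau)=0,
\]
where the last equality holds because $(\bD_0\tau)^2=0$. As $T_\xi$ is unipotent in each degree, the claim follows. Thus $\det(X^\dagger X)=\det(X_0^\dagger X_0)$. Combining this with \eqref{E:detZ1} and \eqref{E:detZ2}, we obtain \eqref{E:detZ}.
\end{proof}

\subsection{Construction of regulators}

If $(E,D)$ is a graded complex, we use $\e^P$ to identify its cohomology with that of $D_\e=\e^PD\e^{-P}$.

\begin{lemma}\label{L:reg1}
For every graded Rockland complex, $D_\e$ has a regulator for which $\LIM\log\|-\|_G$ is the logarithm of the torsion \eqref{E:tor}.
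\end{lemma}

\begin{proof}
Form $V_\e$, $W_\e$, and $B_\e$ from $D_\e$ and $S_\e$, in the same way as $V$, $W$, and $B$ were formed from $D$ and $S$. Then $W_\e B_\e=\e^{4c}\e^P\Delta\e^{-P}=\Delta_\e$. Let $\hat G$ be the operator of Lemma~\ref{L:Hodge} for these data, and put
\[
G:=\psi(S_\e)^{-P}\psi(\Delta_\e).
\]
By Lemma~\ref{L:calculus}, $G$ is local and invertible in $\cB$, the class of $S_\e$ is invertible in $\cB/\cK$, and $G\equiv B_\e=B_\e^*$. Apply Lemma~\ref{L:ring} in $\cB/\cK$ with $d=D_\e$, $d'=V_\e^{-1}D_\e^*V_\e$, and $w=W_\e V_\e$, so that $b=V_\e^{-1}B_\e$. This gives (R1). Lemma~\ref{L:Hodge} gives (R2).

By \eqref{E:Ghat}, on $E^q$ we have
\[
\det(G^{-1}\hat G)=\det\bigl(\psi(\Delta_\e)^{-1}\psi(S_\e)^PS_\e^{-P}(\Delta_\e+\Pi_0)\bigr)=\frac{\detp(\Delta_\e|_{E^q})}{\prod_p\detp(S_\e|_{E^q_p})^p}.
\]
Moreover, $\langle W_\e^{-1}\e^Pu,\e^Pu\rangle=\langle W^{-1}u,u\rangle$, so $|-|_{\hat G}$ is the norm $|-|$ in \eqref{E:tor}. The assertion now follows from Lemma~\ref{L:zeta}.
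\end{proof}

The next lemma covers pure complexes as well as the de~Rham complex.

\begin{lemma}\label{L:reg2}
Let $D_\e$ be a complex of even $\e$-differential operators. Suppose that $a_q(N_{q+1}-N_q)=\kappa$, and that the operators $\Box_{\e,q}$ formed from $D_\e$ as in \eqref{E:RSop} are coercive. Then $D_\e$ has a regulator with
\begin{equation}\label{E:trunc}
\|-\|_G=\prod_q(\detp\Box_{\e,q})^{(-1)^qN_q/2\kappa}\,|-|_{L^2},
\end{equation}
where $|-|_{L^2}$ is induced by the $L^2$ inner product on $\ker\Box_\e$.
\end{lemma}

\begin{proof}
We omit the subscript $\e$. Let $\Pi$ be the orthogonal projection onto $\ker\Box$, and put $Y:=\psi(\Box)$. In degree $q$, define $G:=Y^{-N_q/\kappa}$ and $\hat G:=(\Box+\Pi)^{-N_q/\kappa}$. Since $\Box$ commutes with $D$ and $D^*$, we have
\[
Q:=[D,G^{-1}D^*G]=DD^*Y^{-1/a'}+D^*DY^{-1/a}
\]
in degree $q$, where $a=a_q$ and $a'=a_{q-1}$. The same formula with $\Box+\Pi$ in place of $Y$ yields $[D,D^\dagger]=1-\Pi$. This proves (R2) and \eqref{E:trunc}.

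By Lemma~\ref{L:calculus}, it remains to show $Q\equiv1$. The families $e:=(D^*D)^aY^{-1}$ and $e':=(DD^*)^{a'}Y^{-1}$ satisfy $ee'=0=e'e$ and $e+e'=1-\exp(-\Box)\equiv1$. They are thus idempotent modulo $\cK$, and
\[
Q^{aa'}=e^{a'}+e'^a\equiv1.
\]
The operator $Q$ is non-negative and commutes with $\Box$. By coercivity, $\sum_{j<aa'}Q^j$ has a bounded inverse, which lies in $\cB$ by Lemma~\ref{L:B}(b). Hence $Q\equiv1$.
\end{proof}

For a pure graded Rockland complex we have $\Box_\e=\e^{2\kappa}\Box$. This family is coercive, as one sees by multiplying the Rockland estimate $\|S^{\kappa j}u\|\le C(\|\Box^ju\|+\|u\|)$ with $\e^{2\kappa j}$. By Lemma~\ref{L:zeta} and \eqref{E:trunc}, $\LIM\log\|-\|_G$ is the logarithm of the torsion \eqref{E:torpure}. Taking into account the identification by $\e^P$, the coefficient of $\log\e$ is
\begin{equation}\label{E:logpure}
\sum_q(-1)^qp_q\bigl(\zeta_q(0)+\dim H^q(E,D)\bigr).
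\end{equation}

\subsection{Proof of Theorem~\ref{T:inv}}

We may use the same volume density for both complexes, absorbing the quotient into a Hermitian metric. Let $\gamma$ be the contraction from Lemma~\ref{L:cone}. Then $\Phi_\e$ and $\gamma_\e$ are even $\e$-differential operators. Apply Proposition~\ref{P:key} to the regulators just constructed, and take constant terms. By Proposition~\ref{P:trace},
\[
\log\frac{\|-\|_{E,D}}{\Phi^*\|-\|_{E',D'}}=\LIM\tr K=\int_M\alpha_n,
\]
where $\alpha_n$ is locally computable and vanishes for odd $n$. The last assertion of the theorem is the case $\Phi=1$. \qed

\section{Comparison with the Ray--Singer torsion}\label{S:RS}

We now compare a graded resolution with the de~Rham complex, which we regulate by the Hodge Laplacians of Riemannian metrics adapted to the scale $\e$.

\subsection{The rescaled de~Rham complex}\label{SS:deRham}

A filtration on a flat bundle $F$ is \emph{compatible} if $\nabla^F_X$ maps sections of $F_{\ge p}$ to sections of $F_{\ge p-w}$ for all $X\in\Gamma^\infty(T^{-w}M)$. Use $g$ and $h$ to identify $TM=\bigoplus_w\mathfrak t^{-w}M$ and $F=\bigoplus_pF_p$. Give $(\mathfrak t^{-w}M)^*$ the weight $w$, and extend the weights additively to $\Lambda^*T^*M\otimes F$. Then $(\Omega^*(M;F),d)$ is a graded complex. It is graded Rockland by \cite[Theorem~5.2]{R01} and \cite[Theorem~B]{DH22}. By Lemma~\ref{L:cone}, so is every graded resolution of $F$.

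Put $Q_\e:=d_\e+d_\e^*$ and $\Box_\e:=Q_\e^2$, where the adjoint is taken with respect to $g$ and $h$.

\begin{lemma}\label{L:coercive}
The family $\Box_\e$ is coercive.
\end{lemma}

\begin{proof}
Let $X_i$ be a local graded orthonormal frame, and put $Y_i:=\e^{w_i}\nabla_{X_i}$ for a weight preserving metric connection. Then $Q_\e=\sum c(X_i)Y_i+b_\e$, where $c$ denotes Clifford multiplication for $g$ and the bundle map $b_\e$ is polynomial in $\e$. The commutators $[Y_i,Y_j]$ are combinations of $1$ and the $Y_k$, with coefficients polynomial in $\e$. Integration by parts and a partition of unity give
\[
\sum_i\|Y_iu\|\le C(\|Q_\e u\|+\|u\|).
\]
The commutator of $Q_\e$ with a word of length $l$ in the $Y_i$ is a combination of words of length at most $l$, again with coefficients polynomial in $\e$. By induction, every word $Y^I$ of length $l$ satisfies $\|Y^Iu\|\le C\sum_{j\le l}\|Q_\e^ju\|$.
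\end{proof}

Lemma~\ref{L:reg2}, with $N_q=q$ and $a_q=\kappa=1$, thus provides a regulator for $d_\e$. The next lemma compares its truncated torsion with the zeta regularized one at the same value of $\e$.

\begin{lemma}\label{L:UV}
For each $q$ there is an asymptotic expansion
\[
\log\detp\Box_{\e,q}-\log\dets\Box_{\e,q}\sim\sum_{j\ge0}\e^{j-n}\int_M\beta_j,
\]
where the densities $\beta_j$ are locally computable and vanish for odd $j$.
\end{lemma}

\begin{proof}
Write $L=\Box_{\e,q}$. The function $\eta(\lambda):=\log(1-e^{-\lambda})+\int_1^\infty e^{-t\lambda}\frac{dt}t$ is a Schwartz function on $[0,\infty)$ with $\eta(0)=\Gamma'(1)$. Splitting the Mellin integral for $\zeta_L$ at $t=1$, we find that the left hand side equals
\[
\tr\eta(L)+\partial_s\big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}\tr e^{-tL}\,dt.
\]
Choose an even cutoff function $\chi$ on $\R$ with small support which equals one near zero, and put
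\[
\varphi_t(\lambda):=(4\pi t)^{-1/2}\int_\R\chi(u)e^{-u^2/4t}\cos(u\sqrt\lambda)\,du.
\]
All Schwartz seminorms of $e^{-t\lambda}-\varphi_t(\lambda)$ on $[0,\infty)$ are $O(t^\infty)$. Therefore
\[
\tilde\eta(\lambda):=\eta(\lambda)+\int_0^1\bigl(e^{-t\lambda}-\varphi_t(\lambda)\bigr)\frac{dt}t
\]
is a Schwartz function. Our expression becomes $\tr\tilde\eta(L)+\int_M\beta(L)$, where
\[
\beta(L)(x):=\partial_s\big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}\tr\bigl(\varphi_t(L)(x,x)\bigr)\,dt.
\]
The first summand has an expansion of the required form by Lemma~\ref{L:calculus} and Proposition~\ref{P:trace}.

For the second summand, consider $L_{x,\e}:=U_\e LU_\e^{-1}$ on the ball $|v|\le2$. By \eqref{E:priv}, this extends to a smooth family of non-negative, formally self-adjoint operators of Laplace type for $|\e|\le\e_0$. It is also smooth in $x$ on the domain of each frame. If the support of $\chi$ is small enough, then by finite propagation speed $\beta(L)(x)$ depends only on the restriction of $L_{x,\e}$ to the unit ball.

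We may therefore compute on a flat torus containing the larger ball, using the operator $\chi_1L_{x,\e}\chi_1+\chi_2\Delta_{\mathrm{flat}}\chi_2$. Here $\chi_1^2+\chi_2^2=1$, and $\chi_1$ is supported in $|v|<2$ and equals one on the unit ball. On a closed manifold, the heat kernel of a smooth family of Laplace type operators and its small time expansion depend smoothly on the parameters \cite[Section~2.7]{BGV92}. So do the kernels of Schwartz functions of these operators. Hence
\[
\beta(L)(x)=\e^{-n}b(x,\e)\,|dy|,
\]
where $b$ is smooth for $|\e|\le\e_0$. For small $\e$, the value $b(x,\e)$ depends only on the data in a small neighborhood of $x$. Its Taylor coefficients at $\e=0$ are thus locally computable. Finally, the reflection $v\mapsto(-1)\cdot v$, combined with $(-1)^P$, conjugates $L_{x,\e}$ to $L_{x,-\e}$. Hence $b$ is even in $\e$.
\end{proof}

\subsection{The anomaly formula}

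Let $P$ act by $w$ on $\mathfrak t^{-w}M$. Put $g_\e:=g(\e^{-P}-,\e^{-P}-)$ and $h_\e:=h(\e^P-,\e^P-)$. For $u\in\Omega^*(M;F)$ we have $\|\e^Pu\|^2_{g,h}=\e^n\|u\|^2_{g_\e,h_\e}$. Hence $\Box_\e$ is conjugate to the Hodge Laplacian of $(g_\e,h_\e)$. The torsion \eqref{E:torpure} of the complex $d_\e$ is therefore
\[
\|-\|_\e:=\e^{n\chi(M)\rk(F)/2}\,\|-\|_{\RS,g_\e,h_\e}.
\]

\begin{lemma}\label{L:anomaly}
We have
\[
\log\|-\|_\e=\log\|-\|_{\RS,\cD}+\log\e\cdot\chi(M)\sum_p\bigl(\tfrac n2+p\bigr)\rk F_p+\int_M\omega_\e,
\]
where $\omega_\e$ is a Laurent polynomial with locally computable coefficients, and $\omega_{-\e}=(-1)^n\omega_\e$.
\end{lemma}

\begin{proof}
The anomaly formula of Bismut and Zhang \cite[Theorem~0.1]{BZ92} reads
\[
\log\frac{\|-\|_{\RS,g',h'}}{\|-\|_{\RS,g,h}}=\int_M\log\frac{|-|_{\det F,h'}}{|-|_{\det F,h}}\,e(\nabla^g)-\frac12\int_M\theta(h')\wedge\tilde e(\nabla^g,\nabla^{g'}).
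\]
Here $e$ is the Euler form, $d\tilde e(\nabla,\nabla')=e(\nabla')-e(\nabla)$, and both $e$ and $\tilde e$ vanish for odd $m$. For $h'=h_\e$, the quotient of norms on $\det F$ is the constant $\e^{\sum_pp\rk F_p}$. In particular $\theta(h_\e)=\theta$, a closed form.

Using the isometry $\e^P\colon(TM,g)\to(TM,g_\e)$, pull $\nabla^{g_\e}$ back to a $g$-metric connection $\nabla^{(\e)}$. Since $\e^P$ is $\nabla^0$-parallel, we have
\[
\tilde e(\nabla^g,\nabla^{g_\e})=\tilde e(\nabla^0,\nabla^{(\e)})-\tilde e(\nabla^0,\nabla^g)
\]
modulo exact forms. On the right hand side we use the transgression along straight lines. By \eqref{E:RSD}, the stated formula holds with $\omega_\e=-\frac12\theta\wedge\tilde e(\nabla^0,\nabla^{(\e)})$. Koszul's formula shows that this is a Laurent polynomial in $\e$.

As $g_{-\e}=g_\e$, the isometry $(-1)^P$ of $TM$ conjugates $\nabla^{(\e)}$ to $\nabla^{(-\e)}$, and it preserves $\nabla^0$. Its determinant is $(-1)^n$, so it multiplies the Pfaffian by $(-1)^n$.
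\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:proof}

Let $\Phi$ be the graded quasi-isomorphism from $(E,D)$ to $\Omega^*(M;F)$. Let $(G,\hat G)$ be the regulator for $D_\e$ from Lemma~\ref{L:reg1}, or from Lemma~\ref{L:reg2} if we use the torsion \eqref{E:torpure}. Let $(G',\hat G')$ be the regulator for $d_\e$ from Section~\ref{SS:deRham}. By Lemma~\ref{L:cone} and Proposition~\ref{P:key}, there is a local family $K\in\cK$ with $\log\|-\|_G=\log\|-\|_{G'}+\tr K$. By \eqref{E:trunc}, this means
\begin{equation}\label{E:final}
\log\|-\|_G=\log\|-\|_\e+\frac12\sum_q(-1)^qq\log\frac{\detp\Box_{\e,q}}{\dets\Box_{\e,q}}+\tr K.
\end{equation}
The constant term of the left hand side is $\log\|-\|_{E,D}$. The three terms on the right hand side are described by Lemma~\ref{L:anomaly}, Lemma~\ref{L:UV}, and Proposition~\ref{P:trace}. Their constant terms add up to $\log\|-\|_{\RS,\cD}$ plus three integrals of locally computable densities. Each of these densities vanishes if $n$ is odd. \qed

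\section{Rumin and BGG complexes}\label{S:examples}

\subsection{Formally exact complexes}

Graded resolutions can be recognized from their symbols. Let $(E,D)$ be a graded complex with $E^q=0$ for $q<0$, and let $\sigma_x(D)$ act on polynomial maps $\mathcal T_xM\to E_x$. We call $(E,D)$ \emph{formally exact of finite type} if, for every $x$, this complex is exact in positive degrees and has a finite dimensional kernel in degree zero. The following argument adapts Spencer's construction \cite{Sp69} to weighted jets \cite{Mo02}.

\begin{proposition}\label{P:formal}
If $(E,D)$ is formally exact of finite type, then the local solutions of $Du=0$ in degree zero are the parallel sections of a flat bundle $F$ with a compatible filtration, and $(E,D)$ is a graded resolution of $F$.
\end{proposition}

\begin{proof}
Let $J$ be the bundle of infinite jets of $E$. Its sections are the $C^\infty(M)$-linear functionals on the differential operators $A\colon\Gamma^\infty(E)\to C^\infty(M)$. Let $J_{\ge s}$ be the annihilator of the operators of graded order $s-1$, where functions have weight zero. By the Poincar\'e--Birkhoff--Witt theorem, $J/J_{\ge s}$ is a vector bundle of finite rank. The space $\gr_sJ_x$ consists of the polynomial maps $\mathcal T_xM\to E_x$ whose component of weight $p$ is homogeneous of degree $s-p$. The differential $D$ induces a filtration preserving bundle map $D_J$ with $\gr(D_J)=\sigma(D)$.

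The cohomology of $\gr_sJ_x$ is concentrated in degree zero, so its dimension is an Euler characteristic. It is therefore independent of $x$, and it vanishes for large $s$. Hence $\gr(D_J)$ has constant ranks, and $\gr J$ admits a smooth deformation retraction onto its cohomology. Split the filtration and apply the homological perturbation lemma \cite{Cr04}. The series converge because $D_J-\gr(D_J)$ strictly raises weights. We find that $F:=\ker(D_J|_{J^0})$ is a filtered vector bundle, with $\gr F$ the kernel of $\sigma(D)$ in degree zero. We also obtain filtration preserving bundle maps $\pi\colon J\to F$ and $\eta\colon J^q\to J^{q-1}$ such that $\pi\iota=1$ and $[D_J,\eta]=1-\iota\pi$, where $\iota$ is the inclusion.

The Spencer connection on $J$ is given by $(\nabla_X\phi)(A)=X(\phi(A))-\phi(XA)$. It is flat, compatible with the filtration, and commutes with $D_J$. Its parallel sections are the jets $j^\infty u$ of sections. Hence it restricts to a flat connection on $F$ with the asserted parallel sections.

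Equip $\Omega^*(M;J)$ with the total differential $d^\nabla+D_J$, using Koszul signs. Then $j^\infty$ and $\iota$ are chain maps into this complex. By the perturbation lemma, the finite sum $\pi':=\pi\sum_j(-d^\nabla\eta)^j$ is a chain map to $\Omega^*(M;F)$ with $\pi'\iota=1$. Thus $\Phi:=\pi'j^\infty$ is a chain map of graded order zero. It involves only finite jets, because the weights of $F$ are bounded.

The map $\gr(j^\infty)$ is a fiberwise quasi-isomorphism by the Poincar\'e lemma for polynomial forms on $\mathcal T_xM$. The map $\gr(\iota)$ is one by hypothesis, and hence so is its left inverse $\gr(\pi')$. Therefore $\Phi$ is a graded quasi-isomorphism.
\end{proof}

\subsection{Proof of Corollary~\ref{C:odd}}

The Rumin complex is defined whenever the Betti numbers of $\mathfrak t_xM$ do not depend on $x$, and it can be twisted by any flat bundle $F$. On a flat parabolic geometry, each tractor bundle $F$ is flat and carries a compatible filtration. It is unimodular since the structure group is semisimple.

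In both situations, an invertible operator of graded order zero, with inverse of graded order zero, conjugates $\Omega^*(M;F)$ to the direct sum of the Rumin or BGG complex and an acyclic tensorial complex. See \cite[Theorem~2.6]{R01} and \cite[Theorem~E]{DH22}. The inclusion of the first summand is a graded quasi-isomorphism.

Choose $h$ unimodular. If $n$ is odd, Theorem~\ref{T:main} gives $\|-\|_{E,D}=\|-\|_{\RS,g,h}$. The right hand side is the Reidemeister torsion by \cite{Ch79,M78,M93,BZ92}. \qed

\begin{example}
On a closed oriented conformally flat 3-manifold, the BGG complex of the adjoint tractor bundle is the conformal deformation complex
\[
\Gamma^\infty(TM)\xrightarrow{K}\Gamma^\infty(S^2_0T^*M)\xrightarrow{C}\Gamma^\infty(S^2_0T^*M)\xrightarrow{K^*}\Gamma^\infty(TM).
\]
Here $K$ is the conformal Killing operator, and the third order operator $C$ is the linearized Cotton tensor. This complex is pure. If it is acyclic, then
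\[
\dets(C^*C)^{1/2}\big/\dets(K^*K)
\]
is the Reidemeister norm of $1\in\sdet H^*(M;F)=\C$, where $F$ is the complexified adjoint tractor bundle.
\end{example}

\subsection{Proof of Corollary~\ref{C:all}}

After twisting with a unitary flat bundle of rank $k$, the data are locally isomorphic to the orthogonal sum of $k$ copies of the original data. All our constructions respect such sums. Hence the density $\alpha$ in Theorem~\ref{T:main} and the form $\theta$ in \eqref{E:RSD} are both multiplied by $k$. This proves (a).

For (b), compare the coefficients of $\log\e$ in \eqref{E:final}. On the left hand side the coefficient is \eqref{E:logpure}. On the right hand side only the first term contributes, and its coefficient is given by Lemma~\ref{L:anomaly}. \qed

\begin{thebibliography}{BGV92}

\bibitem[AQ22]{AQ22} P.~Albin and H.~Quan, \emph{Sub-Riemannian limit of the differential form heat kernels of contact manifolds}, Int. Math. Res. Not. (2022), 5818--5881.

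\bibitem[BGV92]{BGV92} N.~Berline, E.~Getzler, and M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[BZ92]{BZ92} J.-M.~Bismut and W.~Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque \textbf{205} (1992).

\bibitem[BG04]{BG04} T.~Branson and A.~R.~Gover, \emph{Detour torsion}, abstract 1001-53-300, AMS meeting, Evanston, 2004.

\bibitem[BFK01]{BFK01} D.~Burghelea, L.~Friedlander, and T.~Kappeler, \emph{Relative torsion}, Commun. Contemp. Math. \textbf{3} (2001), 15--85.

\bibitem[BH06]{BH06} D.~Burghelea and S.~Haller, \emph{Euler structures, the variety of representations and the Milnor--Turaev torsion}, Geom. Topol. \textbf{10} (2006), 1185--1238.

\bibitem[CSS01]{CSS01} A.~\v Cap, J.~Slov\'ak, and V.~Sou\v cek, \emph{Bernstein--Gelfand--Gelfand sequences}, Ann. of Math. \textbf{154} (2001), 97--113.

\bibitem[CR08]{CR08} P.~Carrillo Rouse, \emph{A Schwartz type algebra for the tangent groupoid}, in: K-theory and noncommutative geometry, Eur. Math. Soc., 2008.

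\bibitem[Ch79]{Ch79} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. \textbf{109} (1979), 259--322.

\bibitem[Cr04]{Cr04} M.~Crainic, \emph{On the perturbation lemma, and deformations}, arXiv:math/0403266.

\bibitem[DH20]{DH20} S.~Dave and S.~Haller, \emph{The heat asymptotics on filtered manifolds}, J. Geom. Anal. \textbf{30} (2020), 337--389.

\bibitem[DH22]{DH22} S.~Dave and S.~Haller, \emph{Graded hypoellipticity of BGG sequences}, Ann. Global Anal. Geom. \textbf{62} (2022), 721--789.

\bibitem[DS99]{DS99} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge Univ. Press, 1999.

\bibitem[EY19]{EY19} E.~van Erp and R.~Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. \textbf{756} (2019), 151--182.

\bibitem[H22]{H22} S.~Haller, \emph{Analytic torsion of generic rank two distributions in dimension five}, J. Geom. Anal. \textbf{32} (2022); arXiv:2107.02062.

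\bibitem[H23]{H23} S.~Haller, \emph{Analytic torsion of nilmanifolds with $(2,3,5)$ distributions}, arXiv:2311.16647.

\bibitem[He26]{He26} N.~Henningsen, \emph{Analytic torsion for symmetric contact manifolds}, arXiv:2609.13952.

\bibitem[J14]{J14} F.~Jean, \emph{Control of nonholonomic systems: from sub-Riemannian geometry to motion planning}, Springer, 2014.

\bibitem[K20]{K20} A.~Kitaoka, \emph{Analytic torsions associated with the Rumin complex on contact spheres}, Internat. J. Math. \textbf{31} (2020).

\bibitem[KV95]{KV95} M.~Kontsevich and S.~Vishik, \emph{Geometry of determinants of elliptic operators}, Progr. Math. \textbf{131}, Birkh\"auser, 1995, 173--197.

\bibitem[Mi26]{Mi26} R.~Mickler, \emph{A Cheeger--M\"uller theorem for flat superconnections}, arXiv:2611.11773.

\bibitem[Mo02]{Mo02} T.~Morimoto, \emph{Lie algebras, geometric structures and differential equations on filtered manifolds}, Adv. Stud. Pure Math. \textbf{37} (2002), 205--252.

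\bibitem[M78]{M78} W.~M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem[M93]{M93} W.~M\"uller, \emph{Analytic torsion and R-torsion for unimodular representations}, J. Amer. Math. Soc. \textbf{6} (1993), 721--753.

\bibitem[RS71]{RS71} D.~B.~Ray and I.~M.~Singer, \emph{R-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. \textbf{7} (1971), 145--210.

\bibitem[R94]{R94} M.~Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem[R99]{R99} M.~Rumin, \emph{Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups}, C. R. Acad. Sci. Paris \textbf{329} (1999), 985--990.

\bibitem[R01]{R01} M.~Rumin, \emph{Around heat decay on forms and relations of nilpotent Lie groups}, S\'emin. Th\'eor. Spectr. G\'eom. \textbf{19} (2001), 123--164.

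\bibitem[RS12]{RS12} M.~Rumin and N.~Seshadri, \emph{Analytic torsions on contact manifolds}, Ann. Inst. Fourier \textbf{62} (2012), 727--782.

\bibitem[Sp69]{Sp69} D.~C.~Spencer, \emph{Overdetermined systems of linear partial differential equations}, Bull. Amer. Math. Soc. \textbf{75} (1969), 179--239.

\end{thebibliography}

\end{document}
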